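\documentclass[11pt]{article}
\usepackage{natbib,amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\mb}{\mathbf}
\newcommand{\mbb}{\boldsymbol}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Sig}{\mbb\Sigma}
\newcommand{\iid}{i.i.d.\ }

\title{Hidden collinearity: the computational limit of inference in sparse high-dimensional regression without assumptions on the design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tests and confidence intervals in sparse regression usually rest on a condition on the design that nobody checks. We ask whether a fast procedure can check the condition or do without it. Under the bipartite planted clique conjecture, the answer changes abruptly when the permitted sparsity passes $\sqrt n$, where $n$ is the sample size. Below this point, up to logarithmic factors, convex optimisation gives intervals that are valid for all designs and have length of order $n^{-1/2}$ on well-conditioned Gaussian designs. At sparsity $n^{1/2+\eta}$, with $n^{2+\eta}$ nuisance variables and any $\eta>0$, every polynomial-time test that holds its level for all designs has asymptotically no power on the same Gaussian designs. This holds for individual variables, for groups and for effects as large as $\exp(n^{\delta})$ with some $\delta>0$, although exhaustive search still gives short intervals. The nullspace and compatibility conditions hold for these designs but cannot be certified in polynomial time. The results follow from a reduction that hides a sparse and exponentially accurate linear dependence in a Gaussian design.
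\end{abstract}

\section{Introduction}

There are by now many confidence intervals for the coefficients of a sparse high-dimensional linear model, beginning with \citet{zhang2014}, \citet{geer2014} and \citet{javanmard2014}. Their coverage depends on the design, typically through a restricted eigenvalue condition \citep{bickel2009} or the weaker \emph{compatibility condition} \citep{geer2009}. A user would prefer intervals that are valid for every design and short whenever the design happens to be good. We study when such intervals can be computed.

We work with the linear model
\begin{equation}\label{model}
\mb Y=\mb X\mbb\beta+\sigma\mbb\varepsilon,\qquad \mbb\varepsilon\sim\Nor(\mb 0,\mb I_n),\qquad \|\mbb\beta\|_0\le s,
\end{equation}
where $\mb X\in\R^{n\times p}$ is independent of $\mbb\varepsilon$ and $\|\cdot\|_0$ counts non-zero entries. The bound $s$ is known, and $\sigma=1$ except in Section~\ref{sec:pred}. If the rows of $\mb X$ are \iid $\Nor(\mb 0,\Sig)$, we write $\PP_{\Sig}$ for the law of $\mb X$ and $\PP_{\Sig,\mbb\beta}$ for the law of $(\mb X,\mb Y)$. Limits are taken as $n\to\infty$, with $n\le p\le n^{C}$ for some constant $C$. Vectors, matrices and sets of variables may depend on $n$.

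\citet{meinshausen2015} objected that the usual design conditions cannot be verified, and proposed the group-bound, which is valid for all designs and is computed by linear programming. Its target is the vector of smallest $\ell_1$-norm that reproduces $\mb X\mbb\beta$. To identify this target with $\mbb\beta$ for all $s$-sparse vectors, one needs the \emph{nullspace condition}. Two questions thus remain. Can a fast procedure be valid on all designs for $\mbb\beta$ itself? And is it really impossible to verify the design conditions on ordinary designs, where they do hold?

Sufficient conditions that can be checked by convex optimisation were given by \citet{juditsky2011} and \citet{aspremont2011}; see \citet{juditsky2026} for recent work on linear functionals. On Gaussian designs, the known checks succeed up to a sparsity of about $\sqrt n$, whereas the conditions themselves hold up to order $n/\log p$ \citep{raskutti2010}. Exact verification is NP-hard \citep{bandeira2013,dobriban2016}, but this concerns specially constructed matrices. Reductions from planted clique problems, which \citet{berthet2013} brought into statistics, apply to random matrices. \citet{koiran2014} and \citet{wang2016} used them to show that restricted isometry is hard to certify. They hide a sparse eigenvalue that is too \emph{large}, which is no obstacle to inference. What matters in regression is a sparse eigenvalue close to zero. \citet{ding2021} showed that low-degree polynomials cannot detect one, and \citet{buhai2024} and \citet{kelner2024} derived lower bounds for prediction from the hypothesis that no fast algorithm can. The reduction of \citet{brennan2020} from a planted clique problem lowers a sparse eigenvalue only from $1$ to $1-o(1)$, which \citet{buhai2024} note is not enough for regression. Computational barriers for general linear functionals are studied by \citet{xie2026}.

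Here we give a reduction that lowers a sparse eigenvalue from $1$ to below $\exp(-n^\delta)$. Assume the bipartite planted clique conjecture and take a well-conditioned Gaussian design, for example one with \iid entries. If $s\ge n^{1/2+\eta}$ and there are at least $n^{2+\eta}$ nuisance variables, the reduction has the following consequences.
\begin{enumerate}
\item[(a)] A polynomial-time test of $\mbb\beta_G=\mb 0$ for a group $G$ that has level $\alpha$ for all designs has power at most $\alpha+o(1)$ on this design, even for effects of size $\exp(n^\delta)$. Confidence intervals are correspondingly long.
\item[(b)] No polynomial-time check certifies the nullspace condition of order $s$ for this design, or any condition that implies it.
\item[(c)] If the covariance of the design is unknown, a response that is pure noise cannot be told in polynomial time from one that $s$ variables explain almost perfectly.
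\end{enumerate}
The exponent $1/2$ cannot be lowered in (a) and (b), and the obstacle is purely computational; see Table~\ref{tab}. The lower bounds are conditional on the conjecture. Some assumption of this kind is needed, as they would be false if P were equal to NP.

\begin{table}
\begin{center}
\caption{\label{tab}Length, on a well-conditioned Gaussian design with $p>n^{2+\eta}+1$, of a confidence interval for one coefficient that is valid for all designs (Theorems~\ref{th:upper} and~\ref{th:test}).}
\medskip
\begin{tabular}{lcc}\hline
 & $s\le c\sqrt{n/\log p}$ & $n^{1/2+\eta}\le s\le cn/\log p$\\ \hline
unlimited computation & $O(n^{-1/2}+s\log p/n)$ & $O(n^{-1/2}+s\log p/n)$\\
polynomial time & $O(n^{-1/2}+s\log p/n)$ & at least $\exp(n^\delta)$
\end{tabular}
\end{center}
\end{table}

Section~\ref{sec:upper} describes what can be achieved. The reduction is the subject of Section~\ref{sec:hidden}, and (a)--(c) are derived from it in Section~\ref{sec:cons}. A short discussion follows in Section~\ref{sec:disc}.

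\section{Confidence intervals that are valid for all designs}\label{sec:upper}

The intervals of this section serve as a benchmark. They combine the bias correction of \citet{zhang2014} and \citet{javanmard2014} with a check of the type used by \citet{juditsky2011}, and the rate is that of \citet{cai2017}. We claim no novelty for them.

Choose $\mb w_1,\ldots,\mb w_p\in\R^n$, as functions of $\mb X$, to minimise
\[
r\;=\;\max_{j}\;\max\big\{\sqrt{\log p}\,\|\mb w_j\|_2,\ \|\mb X^T\mb w_j-\mb e_j\|_\infty\big\},
\]
where $\mb e_j$ is the $j$th unit vector. This amounts to $p$ second-order cone programs. Given an estimator $\hat{\mbb\beta}$ and a bound $D\in[0,\infty]$ for its $\ell_1$-error, the interval for $\beta_j$ is
\begin{equation}\label{ci}
\hat\beta_j+\mb w_j^T(\mb Y-\mb X\hat{\mbb\beta})\;\pm\;\big(\Phi^{-1}(1-\alpha/4)\|\mb w_j\|_2+rD\big).
\end{equation}
We consider two choices of $\hat{\mbb\beta}$ and $D$.
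\begin{itemize}
\item[(i)] \emph{Linear programming.} Put $\lambda=r\sqrt{2\log(4p/\alpha)/\log p}$. Let $\hat{\mbb\beta}$ minimise $\|\mb b\|_1$ subject to $\max_j|\mb w_j^T(\mb Y-\mb X\mb b)|\le\lambda$, with $\hat{\mbb\beta}=\mb 0$ if this is infeasible. Put $D=8s\lambda$ if $4sr\le1$ and $D=\infty$ otherwise.
\item[(ii)] \emph{Exhaustive search.} Let $\hat{\mbb\beta}$ be a least squares estimator among the $s$-sparse vectors. With $t^2=2\log(2p^{2s}/\alpha)$, put $D=2\sqrt{2s}\,(\sqrt{2s}+t)/\sqrt{n\phi_{2s}(\mb X)}$, where
\[
\phi_k(\mb X)=\min\big\{\|\mb X\mb h\|_2^2/n:\ \|\mb h\|_2=1,\ \|\mb h\|_0\le k\big\}
\]
is the smallest sparse eigenvalue.
\end{itemize}
We use the following fact several times \citep[Theorem~II.13]{davidson2001}. If an $l\times m$ matrix with $l\ge m$ has \iid standard normal entries, then for $x>0$ its extreme singular values satisfy
\begin{equation}\label{ds}
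\PP(\sigma_{\max}>\sqrt l+\sqrt m+x)\le e^{-x^2/2},\qquad \PP(\sigma_{\min}<\sqrt l-\sqrt m-x)\le e^{-x^2/2}.
\end{equation}

\begin{theorem}\label{th:upper}
With either choice, the interval~(\ref{ci}) covers $\beta_j$ with probability at least $1-\alpha$ for every fixed $\mb X$ and every $s$-sparse $\mbb\beta$. Suppose the eigenvalues of $\Sig_0$ lie in $[1/\kappa,\kappa]$ for a constant $\kappa$. There is a $c=c(\kappa)>0$ such that, under $\PP_{\Sig_0}$ and with probability tending to one, the length is $O(n^{-1/2}+s\log p/n)$, provided $s\le c\sqrt{n/\log p}$ for choice~(i) and $s\le cn/\log p$ for choice~(ii).
\end{theorem}

\emph{Proof:} Let $\mb h=\hat{\mbb\beta}-\mbb\beta$. The centre of~(\ref{ci}) differs from $\beta_j$ by $\mb w_j^T\mbb\varepsilon+(\mb e_j-\mb X^T\mb w_j)^T\mb h$. Coverage thus follows if $\|\mb h\|_1\le D$ with probability at least $1-\alpha/2$.

In~(i), a union bound shows that $\mbb\beta$ is feasible with this probability. Then $\|\hat{\mbb\beta}\|_1\le\|\mbb\beta\|_1$, so that $\|\mb h\|_1\le2s\|\mb h\|_\infty$. Also $|h_j|\le|\mb w_j^T\mb X\mb h|+r\|\mb h\|_1\le2\lambda+r\|\mb h\|_1$ for all $j$. If $4sr\le1$, the two bounds give $\|\mb h\|_1\le8s\lambda$.

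In~(ii), we have $\|\mb X\mb h\|_2^2\le2\mbb\varepsilon^T\mb X\mb h$. By Gaussian concentration and a union bound, the projections of $\mbb\varepsilon$ on all spans of $2s$ columns have norm at most $\sqrt{2s}+t$, with probability at least $1-\alpha/2$. Then $\|\mb X\mb h\|_2\le2(\sqrt{2s}+t)$, and $\|\mb h\|_1\le\sqrt{2s}\|\mb h\|_2\le D$.

For the length, try $\mb w_j=\mb X\Sig_0^{-1}\mb e_j/n$. Each entry of $\mb X^T\mb w_j-\mb e_j$ is then a mean of $n$ independent centred products of two Gaussian variables with variances at most $\kappa$, and $n\|\mb w_j\|_2^2$ is at most $\kappa/n$ times a $\chi^2_n$-variable. Bernstein's inequality and a union bound give $r=O(\sqrt{\log p/n})$ with probability tending to one. For small $c$, this implies $4sr\le1$ in case~(i). In case~(ii), (\ref{ds}) and a union bound give $\phi_{2s}(\mb X)\ge1/(4\kappa)$. In both cases $D=O(s\sqrt{\log p/n})$. \hfill$\square$

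\medskip
The event $4sr\le1$ is a certificate that the design is good. It stops occurring near $s=\sqrt n$, and one might hope that a better relaxation, or a different approach altogether, would reach further. The rest of the paper shows that it would not.

\section{Hidden collinearity}\label{sec:hidden}

The effect of a group cannot be established if a few other variables reproduce it. We show that such a set of variables can be built into a Gaussian design without leaving a trace that a fast procedure could find.

\subsection{Assumptions}

We call a procedure \emph{efficient} if it is computed by randomised Boolean circuits of size polynomial in $n$, which read each data entry in fixed-point form with polynomially many digits. This includes randomised polynomial-time algorithms. It also allows a procedure to depend on quantities such as $s$ or $G$ in an arbitrary way. A test is a procedure with values in $\{0,1\}$.

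In the \emph{bipartite planted clique problem} one observes an $M_1\times M_2$ matrix of bits. Under the null hypothesis, the bits are independent and fair. Under the alternative, a uniformly chosen $K_1\times K_2$ submatrix is overwritten with ones. We fix constants $\eta\in(0,1/2)$ and $\kappa\ge1$, put $\delta=\eta/60$, and make two assumptions.
\begin{enumerate}
\item[(A~I)] If $n\le M_i\le n^{C'}$ and $K_i\le n^{-c'}\sqrt{M_i}$ for $i=1,2$ and some constants $c',C'>0$, then for every efficient test of the bipartite planted clique problem, the sum of the two error probabilities has a positive limit inferior.
\item[(A~II)] The matrix $\Sig_0$ is a positive definite correlation matrix, and $J$ is a set of at least $n^{2+\eta}$ variables with
\[
(\Sig_0)_{JJ}\preceq\kappa\mb I\qquad\mbox{and}\qquad\Sig_0\succeq\kappa^{-1}\mb D_J .
\]
Here $\mb D_J$ is the diagonal matrix with ones on $J$ and zeros elsewhere.
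\end{enumerate}
Assumption (A~I) is the bipartite planted clique conjecture, as used by \citet{brennan2020}, stated here for circuits and for all large $n$. We need it only with a polynomial margin below the square-root threshold, and only to exclude tests whose errors vanish. Evidence for it is given there and in \citet{feldman2017}.

Assumption (A~II) describes the design on which the procedures will fail. It holds for every large enough set $J$ if the eigenvalues of $\Sig_0$ lie in $[1/\kappa,\kappa]$. The variables outside $J$, among them the group to be tested, may be arbitrarily strongly correlated with each other.

\subsection{A chain of corrections}\label{sec:chain}

Let $\mb x^0\sim\Nor(\mb 0,\Sig_0)$ be a row of the original design. We want to reproduce a given linear combination $\mb u^T\mb x^0$, where
\begin{equation}\label{u}
\mb u^T\Sig_0\mb u=1\qquad\mbox{and}\qquad\|\mb u_J\|_0\le|J|/2 .
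\end{equation}
We add a very small multiple of $\mb u^T\mb x^0$ to some of the variables in $J$. A weighted sum of these is a poor copy of $\mb u^T\mb x^0$. We then add a small multiple of the \emph{error} of this copy to a second set of variables. Their sum removes the first error and leaves a smaller one, which is passed to a third set, and so on. The idea of repeatedly transmitting the previous error is familiar from feedback coding \citep{schalkwijk1966}. The difficulty here is to keep each step hidden.

With $\gamma=\eta/10$, put
\begin{equation}\label{par}
T=\lceil n^{\gamma/5}\rceil,\quad N=\lceil n^{2+8\gamma}\rceil,\quad b=\lceil n^{3\gamma}\rceil,\quad q=\frac{2nb}{N},\quad\rho=n^{-1/2-\gamma},\quad\mu=\frac1{\log n},
\end{equation}
and
\begin{equation}\label{theta}
\theta_0=\frac1{\sqrt{\kappa n}},\qquad\theta_1=\ldots=\theta_T=\frac{\mu}{6\kappa\sqrt{nb}} .
\end{equation}
We assume from now on that $n$ is large. Then $(T+1)N\le|J|/2$, and we can fix disjoint blocks $J_0,\ldots,J_T\subseteq J$ of size $N$ on which $\mb u$ vanishes. Let $J^*$ be their union. Independently for $t=0,\ldots,T$, do the following.
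\begin{enumerate}
\item Form a \emph{pool} $P_t\subseteq J_t$ by including each variable independently with probability $q$.
\item Split the first $nb$ variables of $P_t$ into consecutive clusters $C_{t,1},\ldots,C_{t,n}$ of size $b$. If $|P_t|<nb$, use the first $nb$ variables of $J_t$ instead.
\item Independently of $P_t$, form $I_t\subseteq\{1,\ldots,n\}$ by including each index independently with probability $\rho$. The \emph{selected} variables are $S_t=\bigcup_{i\in I_t}C_{t,i}$.
\end{enumerate}
These sets are drawn once and are shared by all rows. Put
\[
z_{-1}=\mb u^T\mb x^0,\qquad z_t=\sum_{j\in S_t}x^0_j\quad(t=0,\ldots,T),
\]
and define the modified row $\mb x$ by
\begin{equation}\label{mod}
x_j=\left\{\begin{array}{ll}x^0_j+\theta_tz_{t-1}&\mbox{if }j\in P_t\mbox{ for some }t\in\{0,\ldots,T\},\\ x_j^0&\mbox{otherwise.}\end{array}\right.
\end{equation}
Given the sets, $\mb x$ is a centred Gaussian vector. Let $\Sig$ be its covariance matrix.

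Let $\mathcal E$ be the event that $|P_t|\ge nb$ and $n\rho/2\le|I_t|\le2n\rho$ for all $t$. On $\mathcal E$ we have $S_t\subseteq P_t$ and hence
\begin{equation}\label{ma}
\sum_{j\in S_t}x_j=z_t+g_tz_{t-1},\qquad\mbox{where }g_t=\theta_t|S_t| .
\end{equation}
On this event, define $\mb v\in\R^p$ by
\begin{equation}\label{v}
v_j=\frac{(-1)^t}{g_0\cdots g_t}\quad\mbox{for }j\in S_t,\ t=0,\ldots,T,
\end{equation}
with all other entries zero. Outside $\mathcal E$, put $\mb v=\mb 0$. The terms~(\ref{ma}) telescope under the weights~(\ref{v}). As $z_{-1}=\mb u^T\mb x$, we obtain on $\mathcal E$
\begin{equation}\label{tele}
\mb v^T\mb x\;=\;\mb u^T\mb x+\frac{(-1)^T}{g_0\cdots g_T}\,z_T .
\end{equation}
The parameters are chosen so that all gains $g_t$ are large, which makes the last term exponentially small.

\subsection{The chain cannot be detected}

\begin{theorem}\label{th:main}
Assume (A~I) and (A~II), let $s\ge n^{1/2+\eta}$ and let $\mb u$ satisfy~(\ref{u}). The random pair $(\Sig,\mb v)$ has the following properties.
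\begin{enumerate}
\item[(i)] The matrix $\Sig$ is positive definite, and its restriction to the variables outside $J^*$ equals that of $\Sig_0$. The vector $\mb v$ vanishes outside $J^*$.
\item[(ii)] With probability tending to one,
\[
\|\mb v\|_0\le s/2,\qquad\|\mb v\|_\infty\le1,\qquad(\mb u-\mb v)^T\Sig(\mb u-\mb v)\le\exp(-3n^\delta).
\]
\item[(iii)] For every efficient test $\psi$,
\[
\mathbb E\big[\PP_{\Sig}(\psi(\mb X)=1)\big]-\PP_{\Sig_0}(\psi(\mb X)=1)\;\longrightarrow\;0,
\]
where the expectation is over $\Sig$.
\end{enumerate}
\end{theorem}

The proof is in the Appendix. Part~(iii) is shown by removing the links of the chain one at a time, starting from the end. Two features of the construction make this possible.
\begin{itemize}
\item[(a)] \emph{Each link has a secret of its own.} The pool $P_{t-1}$ is needed to generate block $t-1$, so it must be treated as known when we argue about block $t$. If the whole pool were used in~(\ref{ma}), then $z_{t-1}$ would be known too, and block $t$ could be exposed by its correlation with $z_{t-1}$. The pool is therefore much larger than necessary. Any selection from it of the right size repairs the previous error, and different selections leave different errors behind. The choice $I_{t-1}$ has no influence on blocks $0,\ldots,t-1$.
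\item[(b)] \emph{Each link is a bipartite planted clique.} Its two sides are $I_{t-1}$ and $P_t$. The set $I_{t-1}$ must be smaller than $\sqrt n$ to stay hidden, and with single variables in place of clusters this would give $g_t<1$. Clusters of size $b$ multiply the gain by $\sqrt b$ without enlarging $I_{t-1}$. The price is a larger pool, which is hidden by increasing $N$.
\end{itemize}

\section{Consequences for inference}\label{sec:cons}

\subsection{Tests and confidence intervals for groups of variables}

We ask for validity only on average over Gaussian designs with positive definite covariance. This is weaker than validity for every fixed design, and the coefficients are identifiable in all these models.

\begin{theorem}\label{th:test}
Assume (A~I) and (A~II), let $s\ge n^{1/2+\eta}$, and let $G$ be a group of variables disjoint from $J$. Let $\mb a\in\R^{|G|}$ and let $\psi$ be an efficient test with
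\[
\PP_{\Sig,\mbb\beta}(\psi=1)\le\alpha\qquad\mbox{for all }\Sig\succ0\mbox{ and all }\mbb\beta\mbox{ with }\|\mbb\beta\|_0\le s,\ \mbb\beta_G=\mb a .
\]
If $\|\mb a\|_0+\|\mbb\beta_{G^c}\|_0\le s/2$ and $\|\mb a\|_1,\|\mbb\beta\|_1\le\exp(n^\delta)$, then
\[
\limsup_{n\to\infty}\;\PP_{\Sig_0,\mbb\beta}(\psi=1)\;\le\;\alpha .
\]
Likewise, take $j\notin J$ and an efficient interval for $\beta_j$ with coverage at least $1-\alpha$ for all $\Sig\succ0$ and all $s$-sparse coefficient vectors. If $\|\mbb\beta\|_0\le s/2-1$ and $\|\mbb\beta\|_1\le\exp(n^\delta)$, its length is at least $\exp(n^\delta)$ with $\PP_{\Sig_0,\mbb\beta}$-probability at least $1-2\alpha-o(1)$.
\end{theorem}

\emph{Proof:} We may assume $\mbb\beta_G\ne\mb a$. Extend $\mbb\beta_G-\mb a$ by zeros and write the result as $\tau\mb u$, with $\tau>0$ and $\mb u$ as in~(\ref{u}). As $\Sig_0$ is a correlation matrix, $\tau\le\|\mbb\beta_G-\mb a\|_1\le2\exp(n^\delta)$. Take $(\Sig,\mb v)$ from Theorem~\ref{th:main} and put $\mbb\beta'=\mbb\beta-\tau(\mb u-\mb v)$. Then $\mbb\beta'_G=\mb a$. On the event in part~(ii), $\|\mbb\beta'\|_0\le s$, and the Kullback--Leibler divergence between $\PP_{\Sig,\mbb\beta}$ and $\PP_{\Sig,\mbb\beta'}$ is
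\[
\frac{n\tau^2}2(\mb u-\mb v)^T\Sig(\mb u-\mb v)\;\le\;2n\exp(-n^\delta).
\]
By Pinsker's inequality, $\mathbb E[\PP_{\Sig,\mbb\beta}(\psi=1)]\le\alpha+o(1)$. The map $\mb X\mapsto\psi(\mb X,\mb X\mbb\beta+\mbb\varepsilon)$, with $\mbb\varepsilon$ generated internally, is an efficient test of the design alone. Part~(iii) therefore allows us to replace $\Sig$ by $\Sig_0$, which proves the first claim. For the second, take $G=\{j\}$ and apply the first claim to the two tests that reject if the interval misses $a=\pm\lfloor\exp(n^\delta)\rfloor$. \hfill$\square$

\medskip
To take an example, let $\mb X$ have \iid standard normal entries and let the response be $n^{10}$ times its first column, plus standard noise. No efficient test that is valid for all designs at sparsity $n^{1/2+\eta}$ rejects $\beta_1=0$ with probability above $\alpha+o(1)$. It cannot exclude that $s$ other columns combine to give the first one. The true vector has a single non-zero entry, so the failure is caused by the sparsity that the test has to allow for.

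\subsection{Nullspace and compatibility conditions}

A matrix $\mb X$ satisfies the \emph{nullspace condition} of order $s$ if $\|\mb h_S\|_1<\|\mb h_{S^c}\|_1$ for all $|S|\le s$ and all $\mb h\ne\mb 0$ with $\mb X\mb h=\mb 0$. If it fails, the compatibility constant and the restricted eigenvalue are exactly zero for some set of at most $s$ variables, for every cone parameter $L\ge1$. Call $\mb X$ \emph{degenerate} if it violates the nullspace condition of order $s$ and also has $\phi_s(\mb X)\le\exp(-n^\delta)$. Any useful check of the design has to turn down degenerate matrices.

\begin{theorem}\label{th:cert}
Assume (A~I) and (A~II) and let $s\ge n^{1/2+\eta}$. Let $\psi$ be an efficient test that returns~$1$ with probability at most $\alpha\ge0$ on every fixed degenerate matrix. Then
\[
\limsup_{n\to\infty}\;\PP_{\Sig_0}(\psi(\mb X)=1)\;\le\;\alpha .
\]
\end{theorem}

\emph{Proof:} Apply Theorem~\ref{th:main} with $\mb u=\mb e_j$ for any $j$. By part~(iii), it is enough to show that a design with the random covariance $\Sig$ is degenerate with probability tending to one. Let $\mb h=\mb u-\mb v$, so that $h_j=1$. By part~(ii) and Markov's inequality, with probability tending to one,
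\[
\|\mb h\|_0\le s\qquad\mbox{and}\qquad\|\mb X\mb h\|_2^2\le n\exp(-2n^\delta).
\]
This gives the bound on $\phi_s(\mb X)$. Next fix a set $F\subseteq J\setminus(J^*\cup\{j\})$ of $9n$ variables. The rows of $\mb X_F$ have covariance $(\Sig_0)_{FF}\succeq\mb I/\kappa$. By~(\ref{ds}), $\mb X_F\mb X_F^T\succeq(n/\kappa)\mb I_n$ with probability tending to one. There is then a vector $\mb d$ supported on $F$ with $\mb X\mb d=\mb X\mb h$ and
\[
\|\mb d\|_1\le3\sqrt n\,\|\mb d\|_2\le3\sqrt\kappa\,\|\mb X\mb h\|_2<1\le\|\mb h\|_1 .
\]
The vectors $\mb h$ and $\mb d$ have disjoint supports. Hence $\mb h-\mb d$ violates the nullspace condition, with $S$ the support of $\mb h$. \hfill$\square$

\medskip
In the other direction, the check $4sr\le1$ of Section~\ref{sec:upper} implies the nullspace condition, since $\mb X\mb h=\mb 0$ gives $\|\mb h\|_\infty\le r\|\mb h\|_1$. On well-conditioned Gaussian designs with enough variables, this simple check thus reaches the best possible exponent of the sparsity among all efficient checks.

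Passing to groups does not help. Let $G$ be disjoint from $J$ and take $j\in G$ in the proof. The vector $\mb h-\mb d$ then shows that the \emph{group effect compatibility constant} of \citet{meinshausen2015} is zero for the support and signs of $\mb h$. Positivity of this constant for all $s$-sparse sign patterns can therefore not be certified either.

\subsection{Unknown noise level and prediction}\label{sec:pred}

Best subset selection estimates $\mb X\mbb\beta$ with mean squared error of order $\sigma^2s\log p/n$ on every design. \citet{zhangwj2014} proved a computational lower bound for estimators that must return a sparse vector. For unrestricted estimators, \citet{buhai2024} and \citet{kelner2024} gave evidence that about $s^2$ observations are needed. With unknown noise level, this now follows from (A~I).

\begin{theorem}\label{th:pred}
Assume (A~I), $p\ge n^{2+\eta}$ and $s\ge n^{1/2+\eta}$. For every efficient estimator $\hat{\mb m}=\hat{\mb m}(\mb X,\mb Y)\in\R^n$ and all large $n$, there is a model~(\ref{model}) with Gaussian design and $\mathrm{Var}(Y_1)\le2$ in which $\|\hat{\mb m}-\mb X\mbb\beta\|_2^2>n/10$ with probability at least $1/3$.
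\end{theorem}

\emph{Proof:} Apply Theorem~\ref{th:main} to $p+1$ variables, with $\Sig_0=\mb I$, $J=\{1,\ldots,p\}$ and $\mb u=\mb e_{p+1}$. Let $\mb X$ consist of the first $p$ columns, and let $\mb Y$ be the last column plus $\sigma_n\mbb\varepsilon$, where $\sigma_n=\exp(-n^\delta)$. Under $\Sig_0$ this is model~(\ref{model}) with $\mbb\beta=\mb 0$ and $\sigma^2=1+\sigma_n^2$. Under $\Sig$, on the event in part~(ii), it is within Kullback--Leibler divergence $n\exp(-n^\delta)/2$ of the model with $\mbb\beta=\mb v_J$ and $\sigma=\sigma_n$. In the latter model $\mb v^T\Sig\mb v=1+o(1)$, because $\mb u^T\Sig\mb u=1$, and so $\|\mb X\mbb\beta\|_2^2/n\to1$ in probability.

Suppose the claim fails for infinitely many $n$. For these $n$, the event $\|\hat{\mb m}\|_2^2>n/4$ has probability at most $1/3$ under $\Sig_0$. Since $1-1/\sqrt{10}>1/2$, it has probability at least $2/3-o(1)$ under the random $\Sig$. This contradicts part~(iii). \hfill$\square$

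\medskip
The two cases in the proof have noise levels of about $1$ and $\exp(-n^\delta)$. No efficient estimator of the noise level can thus be even roughly correct on all designs.

\section{Discussion}\label{sec:disc}

For well-conditioned Gaussian designs with many variables, we have located the point at which an assumption on the design stops being a convenience and becomes a necessity. Below sparsity $\sqrt n$, the assumption can be replaced by a check. Above it, under the bipartite planted clique conjecture, a fast procedure that is valid for all designs is useless even on a design with independent entries.

A method that has power in this range must therefore give something up. It can take a bound on the eigenvalues of $\Sig$ on trust, or use knowledge of $\Sig$ from elsewhere. It can also change the target, as the group-bound does. Our construction does not affect the $\ell_1$-sparsest target in the example after Theorem~\ref{th:test}, since the competing vector has $\|\mb v\|_1\ge|S_0|/g_0=\sqrt{\kappa n}$. The results thus give a reason for that choice of target. They also show that its agreement with every $s$-sparse coefficient vector cannot be verified.

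Three limitations should be mentioned. The proof needs $p\ge n^{2+\eta}$, because a pool of more than $n$ variables has to be hidden, and we have no result for $n<p\le n^2$. The conjecture is used for graphs whose two sides have sizes of roughly $n$ and $n^2$, and we have not derived the results from the planted clique conjecture for ordinary graphs. Finally, the matrix $\Sig$ has some large eigenvalues as well as the very small one, so we do not establish hardness of the model with a single negative spike that was studied by \citet{ding2021}.

\section{Appendix}

The tests below are described in exact arithmetic. Section~\ref{sec:prec} explains why rounding does not matter. Throughout, the parameters are those in~(\ref{par}) and $n$ is large.

\subsection{Additional Lemmas}

The first lemma turns bits into Gaussian variables. It is a version of the device in \citet{ma2015} and \citet{brennan2018}.

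\begin{lemma}\label{lem:gauss}
There is a randomised map from $\{0,1\}$ to $\R$ whose output is within total variation distance $\exp(-1/(8\mu^2))$ of $\Nor(0,1)$ if the input is a fair bit, and within the same distance of $\Nor(\mu,1)$ if the input is $1$.
\end{lemma}

\emph{Proof:} Let $f_0$ and $f_\mu$ be the two normal densities. Draw $y\sim\Nor(0,1)$ and then a bit that equals $1$ with probability $\min\{1,f_\mu(y)/(2f_0(y))\}$. Repeat until this bit equals the input, and return $y$. The drawn bit equals $1$ with probability $(1-\zeta)/2$, where
\[
\zeta=\int(f_\mu-2f_0)_+\;\le\;1-\Phi\Big(\frac{\log2}\mu-\frac\mu2\Big)\;\le\;\exp\Big(-\frac1{8\mu^2}\Big)
\]
for $\mu\le1/2$. If the input had the law of the drawn bit, the output would be exactly $\Nor(0,1)$. A fair input thus gives an error of at most $\zeta/2$. For input $1$, the output has density $\min\{f_\mu,2f_0\}/(1-\zeta)$. Both this density and $f_\mu$ dominate $\min\{f_\mu,2f_0\}$, which has integral $1-\zeta$, so the error is at most $\zeta$. \hfill$\square$

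\medskip
Since the chain has a growing number of links, each link must be hard to detect even with a small advantage. The next lemma obtains this from (A~I). See \citet{hirahara2024} for much finer amplification results for planted cliques.

\begin{lemma}\label{lem:amp}
Let $\mb W^0$ be an $n\times N$ matrix with \iid standard normal entries. Let $I\subseteq\{1,\ldots,n\}$ and $P\subseteq\{1,\ldots,N\}$ contain each index with probability $\rho$ and $q$ respectively, independently of each other and of $\mb W^0$. Put $\mb W^1=\mb W^0+\mu\mb 1_I\mb 1_P^T$, where $\mb 1_I$ and $\mb 1_P$ are indicator vectors. Under (A~I), every efficient test $\psi$ satisfies, for all large $n$,
\[
\big|\PP(\psi(\mb W^1)=1)-\PP(\psi(\mb W^0)=1)\big|\le n^{-\gamma/4}.
\]
\end{lemma}

\emph{Proof:} Suppose the bound fails along an infinite sequence of $n$, and work along this sequence. Put $R=\lceil n^\gamma\rceil$, $M_1=Rn$ and $M_2=RN$. Given an $M_1\times M_2$ matrix of bits, take its $R$ diagonal blocks of size $n\times N$. Apply Lemma~\ref{lem:gauss} independently to their entries, run $\psi$ independently on each block, and average the $R$ answers. Decide for the alternative if the average is closer to $\PP(\psi(\mb W^1)=1)$ than to $\PP(\psi(\mb W^0)=1)$. This test is efficient.

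Consider first the alternative in which rows and columns join the planted submatrix independently, with probabilities $\rho$ and $q$. The diagonal blocks share no rows or columns. Up to a total variation error of $RnN\exp(-(\log n)^2/8)=o(1)$, they are hence transformed into $R$ independent copies of $\mb W^1$. Under the null hypothesis, they are transformed into independent copies of $\mb W^0$ with the same error. By Hoeffding's inequality, both error probabilities are at most $\exp(-Rn^{-\gamma/2}/2)+o(1)=o(1)$.

With probability tending to one, the numbers of planted rows and columns satisfy $K_1\le2M_1\rho$ and $K_2\le2M_2q$. There are thus fixed values $K_1,K_2$ within these bounds, conditionally on which the error of the second kind is still $o(1)$. Given these values, the planted submatrix is uniformly distributed. Finally,
\[
\frac{K_1}{\sqrt{M_1}}\le2\rho\sqrt{Rn}=O(n^{-\gamma/2}),\qquad\frac{K_2}{\sqrt{M_2}}\le\frac{4nb\sqrt R}{\sqrt N}=O(n^{-\gamma/2}),
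\]
which contradicts (A~I). \hfill$\square$

\subsection{Proof of Theorem~\ref{th:main}}

{\bf Proof of (i).} Order the variables so that those outside $J^*$ come first, followed by $J_0,\ldots,J_T$. As $\mb u$ vanishes on $J^*$, the term $z_{t-1}$ in~(\ref{mod}) depends only on variables that precede $J_t$. Hence $\mb x=\mb L\mb x^0$ for a lower triangular matrix $\mb L$ with unit diagonal, and $\Sig=\mb L\Sig_0\mb L^T$ is positive definite. The other two statements follow from~(\ref{mod}) and~(\ref{v}).

\medskip\noindent
{\bf Proof of (ii).} By Chernoff's bounds,
\[
\PP(\mathcal E^c)\le(T+1)\big(e^{-nb/4}+2e^{-n\rho/8}\big)\longrightarrow0 .
\]
On $\mathcal E$ we have $bn\rho/2\le|S_t|\le2bn\rho$. Therefore
\[
\|\mb v\|_0\le2(T+1)bn\rho=O(n^{1/2+11\gamma/5}),
\]
which is at most $s/2$. Moreover, by~(\ref{theta}),
\[
g_0\ge\frac{n^{2\gamma}}{2\sqrt\kappa},\qquad g_t\ge\frac{\mu\rho\sqrt{nb}}{12\kappa}\ge\frac{n^{\gamma/2}}{12\kappa\log n}\quad(t\ge1).
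\]
All gains thus exceed $e$, and in particular $\|\mb v\|_\infty\le1$. Given the sets, (A~II) yields $\mathrm{Var}(z_T)\le\kappa|S_T|\le\kappa n$. By~(\ref{tele}),
\[
(\mb u-\mb v)^T\Sig(\mb u-\mb v)\le\kappa ne^{-2T}\le\exp(-3n^\delta),
\]
since $T\ge n^{\gamma/5}$ and $\delta=\gamma/6$.

\medskip\noindent
{\bf Proof of (iii).} We use a hybrid argument \citep{goldwasser1984}. Let $\mb U$ be an $n\times p$ matrix with \iid $\Nor(\mb 0,\Sig_0)$ rows, independent of all the sets. For $t=-1,0,\ldots,T$, let $\mb X^{(t)}$ be obtained from $\mb U$ by applying~(\ref{mod}) to each row, but only in the blocks $J_0,\ldots,J_t$. Put $\pi_t=\PP(\psi(\mb X^{(t)})=1)$. The two terms in~(iii) are $\pi_T$ and $\pi_{-1}$. It is enough to show that
\begin{align}
(\mathit I)&:\qquad\pi_0-\pi_{-1}\longrightarrow0,\label{I}\\
(\mathit{II})&:\qquad\max_{1\le t\le T}|\pi_t-\pi_{t-1}|\le2n^{-\gamma/4}\quad\mbox{for all large }n,\label{II}
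\end{align}
because $Tn^{-\gamma/4}\to0$.

For a given $t$, (A~II) implies $\Sig_0-\kappa^{-1}\mb D_{J_t}\succeq0$. We can therefore generate $\mb U$ as follows. Draw $\mb U'$ with \iid $\Nor(\mb 0,\Sig_0-\kappa^{-1}\mb D_{J_t})$ rows and an independent $n\times N$ matrix $\mbb\Gamma$ with \iid standard normal entries, and set
\begin{equation}\label{split}
\mb U_{J_t}=\mb U'_{J_t}+\kappa^{-1/2}\mbb\Gamma,\qquad\mb U_{J_t^c}=\mb U'_{J_t^c}.
\end{equation}
Here subscripts select columns, and we identify $J_t$ with $\{1,\ldots,N\}$.

\medskip\noindent
\emph{Proof of (I).} Use~(\ref{split}) with $t=0$ and condition on $\mb U'$. This fixes all columns outside $J_0$. It also fixes $\mb m=\mb U\mb u/\sqrt n=\mb U'\mb u/\sqrt n$. For $\mb X=\mb X^{(-1)}$, the columns of $\sqrt\kappa(\mb X_{J_0}-\mb U'_{J_0})$ are \iid $\Nor(\mb 0,\mb I_n)$. For $\mb X=\mb X^{(0)}$, after averaging over $P_0$, they are \iid with law
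\[
(1-q)\,\Nor(\mb 0,\mb I_n)+q\,\Nor(\mb m,\mb I_n).
\]
The $\chi^2$-divergence of the second product law from the first is
\[
\big\{1+q^2(e^{\|\mb m\|_2^2}-1)\big\}^N-1 .
\]
By~(\ref{u}), $n\|\mb m\|_2^2$ has a $\chi^2_n$-distribution, so $\|\mb m\|_2^2\le2$ with probability tending to one. On this event the divergence is at most $\exp(e^2Nq^2)-1$, and $Nq^2=4n^2b^2/N=O(n^{-2\gamma})$. The total variation distance between $\mb X^{(0)}$ and $\mb X^{(-1)}$ thus tends to zero, which proves~(\ref{I}).

\medskip\noindent
\emph{Proof of (II).} For each $n$, let $t\ge1$ attain the maximum in~(\ref{II}). We build a test $\psi'$ for the problem of Lemma~\ref{lem:amp}. Its input is an $n\times N$ matrix $\mb W$.

The test first draws $\mb U'$ as in~(\ref{split}), the pools $P_0,\ldots,P_{t-1}$ and the selections $I_0,\ldots,I_{t-2}$ (none if $t=1$). Call this collection $\mathcal H$. It is independent of $(I_{t-1},P_t)$. It determines the columns of $\mb X^{(t-1)}$ outside $J_t$, and these are the same as those of $\mb X^{(t)}$. It also determines the $n\times n$ matrix $\mb V$ whose $i$th column is
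\[
\mb V_i=\sum_{j\in C_{t-1,i}}\mb U'_j .
\]
The $n$ values of $z_{t-1}$, one for each row, form the vector $\mb V\mb 1_{I_{t-1}}$. Put $\mb Q=\mb V/(6\sqrt{\kappa nb})$. By~(\ref{theta}), $\theta_t\mb V=\kappa^{-1/2}\mu\mb Q$, and so
\begin{equation}\label{two}
\mb X^{(t-1)}_{J_t}=\mb U'_{J_t}+\kappa^{-1/2}\mbb\Gamma,\qquad
\mb X^{(t)}_{J_t}=\mb U'_{J_t}+\kappa^{-1/2}\big(\mbb\Gamma+\mu\mb Q\mb 1_{I_{t-1}}\mb 1_{P_t}^T\big).
\end{equation}
The clusters are disjoint subsets of $J$ of size $b$. Given $P_{t-1}$, the rows of $\mb V$ are hence \iid centred Gaussian with covariance at most $\kappa b\mb I_n$. By~(\ref{ds}) with $l=m=n$ and $x=\sqrt n$, the operator norm of $\mb Q$ is at most $1/2$, except with probability $e^{-n/2}$. This event depends on $\mathcal H$ only, and the answer of $\psi'$ may be arbitrary if it fails.

The test now draws a further $n\times N$ matrix $\mb W'$ with \iid standard normal entries and computes
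\[
\tilde{\mbb\Gamma}=\mb Q\mb W+(\mb I_n-\mb Q\mb Q^T)^{1/2}\,\mb W' .
\]
This way of completing the covariance is also used by \citet{brennan2020}. The test fills block $J_t$ with $\mb U'_{J_t}+\kappa^{-1/2}\tilde{\mbb\Gamma}$, takes the other columns from $\mathcal H$, and returns the value of $\psi$ on the resulting design.

Condition on $\mathcal H$, with $\mb Q$ of norm at most $1/2$. The matrix $\mb Q\mb W^0+(\mb I_n-\mb Q\mb Q^T)^{1/2}\mb W'$ has independent centred Gaussian columns with covariance $\mb I_n$, and it is independent of $(I,P)$. If $\mb W=\mb W^0$, then $\tilde{\mbb\Gamma}$ therefore has the conditional law of $\mbb\Gamma$. If $\mb W=\mb W^1$, the term $\mu\mb Q\mb 1_I\mb 1_P^T$ is added, and $(I,P)$ has the conditional law of $(I_{t-1},P_t)$. By~(\ref{two}), the resulting design has the conditional law of $\mb X^{(t-1)}$ in the first case and of $\mb X^{(t)}$ in the second. It follows that
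\[
|\pi_t-\pi_{t-1}|\le\big|\PP(\psi'(\mb W^1)=1)-\PP(\psi'(\mb W^0)=1)\big|+2e^{-n/2}.
\]
The test $\psi'$ is efficient, so Lemma~\ref{lem:amp} gives~(\ref{II}). This completes the proof of the theorem. \hfill$\square$

\subsection{Finite precision}\label{sec:prec}

It remains to check that the tests built in Section~\ref{sec:cons} and in this Appendix can be run by circuits of polynomial size. The loop in Lemma~\ref{lem:gauss} can be stopped after $n$ rounds, which changes its output with probability at most $(2/3)^n$. Apart from this loop, the tests use Gaussian variables, sums, products and the square root of a matrix with spectrum in $[3/4,1]$. They also use constants, which are stored in the circuit. Among these are the index $t$, the decision threshold in Lemma~\ref{lem:amp}, the vector $\mbb\beta$ in Theorem~\ref{th:test}, and a square root of the covariance matrix of a row of $(\mb U',\mb U'\mb u)$, whose entries are bounded by one.

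Outside an event of exponentially small probability, all numbers that occur are bounded by $e^n$. For any polynomial $m=m(n)$, they can therefore be computed to within $2^{-m}$ by a circuit of polynomial size. The approximation can change an outcome only in the acceptance step of Lemma~\ref{lem:gauss}, or when an entry is rounded and passed to the given procedure. The variables concerned have bounded densities: they are uniform, or have density at most $3f_0$, or are mixtures of normal variables with variance at least $1/\kappa$. If $m$ exceeds by $n$ the number of digits read by the given procedure, the probability of any change is exponentially small. This affects none of the bounds above.

\end{document}
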